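\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\let \le \leqslant
\let \ge \geqslant
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\title{Super-roughness of the free field pinned at random phases}
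\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A two-dimensional Gaussian free field (GFF) whose imaginary exponential is pinned to independent uniform phases is predicted to be super-rough below a critical temperature $T_c$: its variance should grow like the square of the logarithm. We prove this for the GFF pinned on a periodic array of holes, a family of models containing every temperature $0<T<T_c$, and for the ground state of the nearest-neighbour discrete Gaussian model on a disordered substrate. For heights of period $2\pi$, the mean square height difference at distance $r$ is $\frac12(1-T^2/T_c^2)^2\log^2r+O(\log r)$. We also show that in a square of side $L$ the height divided by $\sqrt{\log L}$ converges to a multiple of the GFF. The proofs rest on an exact formula for the average over the phases, valid in finitely connected planar domains of any shape.
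\end{abstract}

\section{Introduction}

Consider a planar Gaussian free field (GFF) $\Gamma$, normalized so that its covariance behaves like $-\log|z-w|$. For $0<\sigma<\sqrt2$ the imaginary chaos $e^{i\sigma\Gamma}$ exists as a random distribution \cite{JSW}. Schoug, Sep\'ulveda and Viklund \cite{SSV} used its real part as an observable to compute the dimension of the two-valued sets of \cite{ASW}. Here we ask what happens to the field when the same cosine acts as a potential, with a phase chosen independently at each point. This is the \emph{random-phase sine-Gordon model}, the standard description of a crystal surface on a disordered substrate. Cardy and Ostlund \cite{CO} predicted that it has a glass phase exactly for $\sigma<\sqrt2$. Toner and DiVincenzo \cite{TD} predicted that in this phase the field is \emph{super-rough}, with variance of order $\log^2L$ in a domain of size $L$. We prove super-roughness for a family of models that covers the whole range $0<\sigma<\sqrt2$, and we find the constant.

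Let $D=(-L/2,L/2)^2$ and $\Lambda=D\cap\Z^2$, and let $(\theta_x)_{x\in\Lambda}$ be independent and uniform in $[0,1)$. Fix a closed Jordan domain $B\subset(-\frac12,\frac12)^2$ with analytic boundary and with the symmetries of the square, for instance a disc. We call the sets $x+B$ \emph{holes}. For odd $L$, define a symmetric matrix $Q$ by
\begin{equation}\label{e.Q}
u\cdot Qu=\min\Big\{\int_D|\nabla U|^2:\ U=u_x\text{ on }x+B\text{ for }x\in\Lambda,\ U=0\text{ on }\partial D\Big\}.
\end{equation}
Given $\theta$, sample heights $h\in\theta+\Z^\Lambda$ with
\begin{equation}\label{e.model}
\P(h\mid\theta)\propto\exp\Big(-\frac\pi2\,h\cdot Qh\Big).
\end{equation}
Thus $\sqrt2\pi h_x$ is the value on $x+B$ of a GFF that is constrained to be constant on each hole and to satisfy $e^{i\sqrt2\Gamma}=e^{2\pi i\theta_x}$ there. Equivalently, $h$ is a randomly shifted integer-valued Gaussian field on $\Z^2$ with ferromagnetic, exponentially decaying couplings. We denote by $\langle\cdot\rangle$ the expectation given $\theta$, and by $\E$ the expectation over both $\theta$ and $h$.

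The temperature is set by the effective conductivity of the array of holes,
\begin{equation}\label{e.K}
K=\min\Big\{\int_{[-\frac12,\frac12]^2}|\nabla U|^2:\ U(s)-s_1\text{ is $\Z^2$-periodic},\ U=0\text{ on }B\Big\}>1.
\end{equation}
Making a GFF constant on the holes divides its large-scale covariance by $K$. So the usual parameters are $\sigma^2=2/K$ and $T/T_c=1/K$; see also \eqref{e.thermal0} below. For discs, $K$ increases continuously from $1$ to $\infty$ as the radius goes from $0$ to $\frac12$. We put
\[
\A=1-K^{-2}=1-(T/T_c)^2 .
\]

\begin{thm}\label{thm:main}
For the model \eqref{e.model}, uniformly in odd $L\ge16$ and in $z\in\Lambda$ with $2\le|z|\le L/8$,
\begin{align}
\E[h_0^2]&=\frac{\A^2}{16\pi^2}\log^2L+O(\log L),\label{e.one}\\
\E[(h_0-h_z)^2]&=\frac{\A^2}{8\pi^2}\log^2|z|+O(\log|z|).\label{e.two}
\end{align}
\end{thm}

At zero temperature we can treat the nearest-neighbour interaction. For even $L$, the \emph{ground state} is the almost surely unique minimizer of $\sum_{x\sim y}(h_x-h_y)^2$ over all $h$ with $h_x\in\theta_x+\Z$ on $\Lambda$ and $h=0$ on $\Z^2\setminus\Lambda$.

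\begin{thm}\label{thm:ground}
The ground state satisfies \eqref{e.one} and \eqref{e.two} with $\A=1$, uniformly in even $L\ge16$ and $2\le|z|\le L/8$.
\end{thm}

Both theorems are proved in Section~\ref{sect:estimates}. In the physics literature heights have period $2\pi$, and the coefficient of $\log^2|z|$ in the mean square height difference is called the amplitude.

\begin{cor}
In these models the amplitude depends on $B$ only through the temperature. With $\eps=1-T/T_c\in(0,1]$, it equals
\[
\tfrac12\big(1-T^2/T_c^2\big)^2=2\eps^2-2\eps^3+\tfrac12\eps^4 .
\]
\end{cor}

The first two terms agree with the two-loop renormalization group computation of Ristivojevic, Le Doussal and Wiese \cite{RLW}; see also \cite{PRLSW}. The value $\frac12$ at $T=0$ is close to the simulation results of \cite{ZMS,RB}. We have not seen the full formula conjectured. The closest earlier prediction is $2\eps^2(1-\eps)$, which Le Doussal and Schehr \cite{LDS} extracted from the free fermion computation of \cite{GLL}, and which they noted is at odds with the simulations at $T=0$.

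On the rigorous side, Garban and Sep\'ulveda \cite{GS} proved a lower bound of order $\log L$ for the shifted integer-valued GFF at high temperature, and they drew attention to the super-rough prediction at low temperature. Other kinds of disorder for random surfaces are studied in \cite{DHP,DEG}. To our knowledge, no lower bound of larger order than $\log L$ was known for a random-phase model at any temperature.

The main difficulty is that one has to average a ratio of partition functions over $\theta$. We use the fact that the partition function of \eqref{e.model} is the Riemann theta function of the double of the perforated domain. The Abel map then turns the phases into a configuration of points, one on the boundary of each hole. In these variables an antisymmetry makes the average computable. The result, Proposition~\ref{p.main}, expresses the covariance through the Neumann function of the domain.

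Several of the ideas have precedents. Averaging one fermionic determinant divided by another is the supersymmetric method of \cite{GLL}. Wilms \cite{Wilms} used the Abel map to average the logarithm of the norm of the theta function over the whole complex Jacobian. For the ground state we use the description of Voronoi cells of graph lattices \cite{BHN} and their tilings by spanning trees \cite{ABKS,BBY}. The trace of the second moment of such a cell was computed in \cite{dJS}.

In Section~\ref{sect:gauss} we show that the same exact formulas keep the Laplace transform away from zero, and we deduce the following limit theorem.

\begin{thm}\label{thm:gauss}
In the setting of Theorem~\ref{thm:main} or Theorem~\ref{thm:ground}, the following hold in law under $\P$ as $L\to\infty$.
\begin{enumerate}
\item $h_0/\log L$ converges to a centered Gaussian variable of variance $\A^2/(16\pi^2)$.
\item If $\Gamma$ is a zero-boundary GFF in $(-\frac12,\frac12)^2$ and $\varphi$ is continuous on the closed square, then
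\[
\frac1{L^2\sqrt{\log L}}\sum_{x\in\Lambda}h_x\,\varphi(x/L)\longrightarrow\frac{\A}{2\sqrt2\,\pi}\,(\Gamma,\varphi).
\]
\end{enumerate}
\end{thm}

Our positive-temperature argument needs couplings of the form \eqref{e.Q}. It does not cover the nearest-neighbour model at positive temperature.

Throughout, $c$, $C$ and implicit constants may depend on $B$, but not on $L$.

\subsection{Imaginary chaos and the squared logarithm}

We give some heuristics, which are not used in the proofs.

First consider the threshold $K=1$. If $\Gamma$ and $\Gamma'$ are sampled with the same phases, then $(\Gamma-\Gamma')/\sqrt2$ takes values in $2\lambda\Z$ on the holes. Here $2\lambda=\pi$ is the jump of the GFF across the level lines from which two-valued sets are built. If the phases had no effect on the large-scale thermal fluctuations, then $\sqrt K$ times this difference would be a standard GFF. Its steps would have size $2\lambda\sqrt K$, which is too large when $K>1$.

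The extra logarithm is easiest to see for the ground state. We will show that $\Delta h$ is the divergence of a flow which, up to local noise, is half of the rotated field of arrows in a uniform spanning tree oriented towards its root. The arrow at a point is $e^{i\vartheta}$, where $\vartheta$ is the winding of the branch, and $\vartheta$ converges to $\sqrt2$ times a GFF \cite{BLR}. So the arrows form a discrete imaginary chaos at the critical value $\sqrt2$. At this value the two-point function is $|x-y|^{-2}$, the variance diverges logarithmically, and the renormalized chaos is white noise \cite{JSW}. Therefore $h$ should resemble $\sqrt{\log L}$ times $\Delta^{-1}\dv$ of a white noise, and the latter is a GFF. At positive temperature the arrow becomes the point on the boundary of the hole, and $\A$ appears as the area of a hole in harmonic coordinates.

\section{Preliminaries}

\subsection{Neumann functions}\label{sect:neumann}

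Let $\Omega\subset\C$ be a bounded domain whose boundary consists of disjoint analytic Jordan curves $\gamma_1,\dots,\gamma_g,\gamma_\infty$, where $g\ge2$ and $\gamma_\infty$ is the outer one. Orient them so that $\Omega$ is on the left. Let $N(s,t)$ be a symmetric solution of $-\Delta_sN=\delta_t-|\Omega|^{-1}$ with zero normal derivative. Off the diagonal, $\nabla_s\nabla_tN$ is the kernel of the orthogonal projection of $L^2(\Omega;\C^2)$ onto gradients. In particular $d_sd_tN$ is conformally invariant.

Write $\partial_s,\partial_t$ for derivatives along the curves. For functions $F,G$ on $\gamma_j\times\gamma_k$, and for $j\ne k$, define
\[
I_{jk}(F,G)=\oint_{\gamma_j}\oint_{\gamma_k}\partial_sF\,\partial_tG\,ds\,dt,\qquad W_{jk}=I_{jk}(N,N).
\]
Since derivatives integrate to zero on closed curves, we may replace $\partial_sF(s,t)$ by $\partial_sF(s,t)-\partial_sF(s,t_0)$, and then $\partial_tG(s,t)$ by $\partial_tG(s,t)-\partial_tG(s_0,t)$. This gives
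\begin{equation}\label{e.I}
|I_{jk}(F,G)|\le\|\partial_s\partial_tF\|_{L^1(\gamma_j\times\gamma_k)}\|\partial_s\partial_tG\|_{L^1(\gamma_j\times\gamma_k)}.
\end{equation}
So $I_{jk}$ depends only on mixed derivatives, and $W_{jk}=W_{kj}$ is conformally invariant. The domain $D\setminus\bigcup_{x\in\Lambda}(x+B)$ takes the above form once $D$ is mapped onto a disc. We label its boundary curves by $\Lambda\cup\{\infty\}$.

For the ground state we use the same symbols in a discrete sense. Let $Q$ be the matrix of the form $\sum_{x\sim y}(u_x-u_y)^2$, with $u=0$ off $\Lambda$. Let $G^*$ be the grid with vertex set $(\Z+\frac12)^2\cap D$. Its faces are labelled by $\Lambda\cup\{\infty\}$, and $\gamma_x$ is the boundary of the face $x$, oriented with the face on the right. Fix a root vertex $o$, and let $N$ be the inverse of the nonnegative graph Laplacian of $G^*$ on functions vanishing at $o$. Functions on $G^*$ are interpolated linearly along edges, in each variable. This defines $W_{xy}$, now also for $x=y$, and \eqref{e.I} still holds.

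\subsection{Theta functions}\label{sect:theta}

Let $\omega_j$ be the harmonic measure of $\gamma_j$ in $\Omega$, and let $Q_{jk}=\int_\Omega\nabla\omega_j\cdot\nabla\omega_k$ for $1\le j,k\le g$. This agrees with \eqref{e.Q}. Let $\Sigma$ be the double of $\Omega$, a compact Riemann surface of genus $g$. The forms
\[
v_j=\sum_k(Q^{-1})_{jk}\,({*d\omega_k}-i\,d\omega_k)
\]
are holomorphic in $\Omega$ and real along $\partial\Omega$, so they extend to $\Sigma$. They satisfy $\oint_{\gamma_k}v_j=\delta_{jk}$.

Let $\Sigma^\circ$ be $\Sigma$ cut along $\gamma_1,\dots,\gamma_g$; this is a sphere with $2g$ holes. On a cut, the subscript $+$ denotes boundary values from $\Omega$, and $-$ those from its mirror image. Unless stated otherwise we use the $+$ values. Fix $o\in\gamma_\infty$. The Abel map $J(z)=\int_o^z(v_1,\dots,v_g)$ is well defined on $\Sigma^\circ$ modulo $\Z^g$. With $e_k$ the standard basis vectors,
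\begin{equation}\label{e.abel}
J_\pm\in\R^g\mp\tfrac12\tau e_k,\qquad J_-=J_++\tau e_k\quad\text{on }\gamma_k,\qquad\text{where }\tau=2iQ^{-1}.
\end{equation}
Thus $\tau$ is the period matrix of $\Sigma$, with the $\gamma_k$ as $a$-cycles. The theta function
\[
\Theta(e)=\sum_{q\in\Z^g}\exp(i\pi\,q\cdot\tau q+2\pi i\,q\cdot e),\qquad e\in\C^g,
\]
is $\Z^g$-periodic and satisfies $\Theta(e+\tau e_k)=\exp(-i\pi\tau_{kk}-2\pi i\,e\cdot e_k)\Theta(e)$. By Poisson summation,
\begin{equation}\label{e.poisson}
\sum_{h\in\theta+\Z^g}e^{-\frac\pi2h\cdot Qh}=\det(Q/2)^{-1/2}\,\Theta(\theta).
\end{equation}
In particular $\Theta>0$ on $\R^g$. We need three classical facts; see \cite[Chapters I--II]{Fay} or \cite{Mum}.

\begin{enumerate}
\item[(T1)] (Riemann's theorem.) There is $\kappa\in\C^g$ with the following property. If $z\mapsto\Theta(e-J(z))$ does not vanish identically, then it has exactly $g$ zeros $p_1,\dots,p_g$ on $\Sigma$, and $\sum_kJ(p_k)=e+\kappa$ modulo $\Z^g+\tau\Z^g$.

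\item[(T2)] The prime form $E(z,w)$ is a holomorphic $(-\frac12)$-form in each variable on the universal cover of $\Sigma$. It is antisymmetric and vanishes only when $z$ and $w$ lie over the same point. These zeros are simple, and $E(z,w)\sim w-z$ in a local coordinate. Put
\[
S_e(z,w)=\Theta(e+J(w)-J(z))/E(z,w).
\]
Then $S_e(w,z)S_e(z,o)$ is a single-valued meromorphic $1$-form in $z\in\Sigma$. If $\Theta(e)=0$, then $S_e$ is holomorphic, and Fay's trisecant identity reduces to $S_e(z,w)S_e(z',w')=S_e(z,w')S_e(z',w)$.

\item[(T3)] For $w\in\Omega$, let $\eta_w$ be the unique meromorphic $1$-form on $\Sigma$ with zero periods along $\gamma_1,\dots,\gamma_g$ whose only poles are simple, at $w$ and $o$, with residues $1$ and $-1$. Then $\K(z,w)=d_w\eta_w(z)$ extends to a symmetric bidifferential on $\Sigma\times\Sigma$. It is holomorphic off the diagonal, equals $((z-w)^{-2}+O(1))\,dz\,dw$ near it, and has zero periods along $\gamma_1,\dots,\gamma_g$.
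\end{enumerate}

\begin{lemma}\label{l.KN}
For distinct $s,t\in\partial\Omega$ we have $\K(s,t)=-\pi\,\partial_s\partial_tN(s,t)\,ds\,dt$.
\end{lemma}
\begin{proof}
Near $t$, use a coordinate in which $\Omega$ is the upper half-plane. The form $\K(\cdot,t)/dt$ is determined by its pole and its periods. Hence it is invariant under reflection combined with complex conjugation, so it is real along $\partial\Omega$. It has a primitive in $\Omega$. The real part of this primitive is harmonic, has zero normal derivative, and has the singularity $-\re(z-t)^{-1}$. Since $N(z,t)+\pi^{-1}\log|z-t|$ is smooth near $z=t$, the function $-\pi\partial_tN(\cdot,t)$ has the same three properties. So the two differ by a constant.
\end{proof}

\subsection{The periodic medium}

Let $Y=(\R^2/\Z^2)\setminus B$. For $a=1,2$, let $X_a$ be harmonic on $\R^2\setminus\bigcup_{x\in\Z^2}(x+B)$ with zero normal derivative, and such that $X_a(s)-s_a$ is periodic. Equivalently, $\nabla X_a$ is the component of $e_a$ orthogonal in $L^2(Y)$ to all gradients of periodic functions. We call $X=(X_1,X_2)$ the harmonic coordinates. The first identity below is Keller's duality \cite{Kel}.

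\begin{lemma}\label{l.area}
We have $\int_Y\nabla X_a\cdot\nabla X_b=K^{-1}\delta_{ab}$ and $\oint_{\gamma_x}X_1\,dX_2=-\A$ for $x\in\Lambda$.
\end{lemma}
\begin{proof}
By symmetry the first integral is $K'\delta_{ab}$ for some $K'>0$. By Green's formula, the flux of $\nabla X_1$ is $K'$ through a vertical side of the cell and $0$ through a horizontal side. So the harmonic conjugate $X_1^*$ is such that $X_1^*-K's_2$ is periodic. It is constant on the boundary of each hole, with no net flux through it. Hence $X_1^*/K'$ is, up to an additive constant, the minimizer in \eqref{e.K} for the vertical direction. Its energy is $1/K'$, so $K'=1/K$.

Since $X_1^*-K'X_2$ is periodic,
\[
\int_YdX_1\wedge dX_2=\int_Y\nabla X_1^*\cdot\nabla X_2=K'\int_Y|\nabla X_2|^2=K^{-2}.
\]
By Stokes' theorem the left side is $1+\oint_{\gamma_x}X_1\,dX_2$, where the $1$ comes from the sides of the cell.
\end{proof}

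Extend $u\in\R^\Lambda$ to $\Z^2$ by odd reflection in the sides of $D$. The extension is $2L$-periodic, and its harmonic interpolation vanishes on $\partial D$. So $Q$ acts on it as the Fourier multiplier
\[
\widehat Q(k)=\min\Big\{\int_{[-\frac12,\frac12]^2}|\nabla V|^2:\ V=1\text{ on }B,\ V(s+x)=e^{ik\cdot x}V(s)\text{ for }x\in\Z^2\Big\}.
\]
Let $U=(U_1,U_2)$ be the minimizers in \eqref{e.K} for the two directions. Write $V=e^{ik\cdot U}(1+\phi)$, with $\phi$ periodic and zero on $B$. The energy becomes $\int|\nabla\phi+i(1+\phi)\nabla(k\cdot U)|^2$. Its quadratic part in $\phi$ is coercive. Its linear part is $O(|k|^2)$, because $\int\nabla\phi\cdot\nabla U_a=0$. It follows that $\widehat Q$ is smooth, positive off $2\pi\Z^2$, and
\begin{equation}\label{e.Qhat}
\widehat Q(k)=K|k|^2+O(|k|^4).
\end{equation}

For the ground state we set $X(s)=s$ and $\A=1$, and we read $K$ as $1$ in all formulas from here on. Then Lemma~\ref{l.area} and \eqref{e.Qhat} remain true. In both models $u\cdot Qu\asymp\DD(u)$, where $\DD(u)=\sum_{x\sim y}(u_x-u_y)^2$ with $u=0$ off $\Lambda$.

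\subsection{Fourier sums}

\begin{lemma}\label{l.fourier}
Let $a\in\{0,1\}$, and let $m$ be a smooth function on $(\R^2/2\pi\Z^2)\setminus\{0\}$ with values in a Banach space. Suppose that $m=m_0+m_1$ near $0$, where $m_0$ is smooth and homogeneous of degree $-a$, and $\|\nabla^nm_1(k)\|\le C_n|k|^{1-a-n}$ for all $n$. Then for $x\in\Z^2$ with $0<|x|_\infty\le L$,
\[
\frac1{(2L)^2}\sum_{0\ne k\in\frac\pi L\Z^2/2\pi\Z^2}e^{ik\cdot x}m(k)=\check m_0(x)+O(|x|^{a-3}+L^{a-2}),
\]
where $\check m_0$ is the inverse Fourier transform of $m_0$ on $\R^2$, which is homogeneous of degree $a-2$. At $x=0$ the sum is $O(1)$.
\end{lemma}
\begin{proof}
Split $m$ smoothly into pieces supported on $|k|\asymp1/r$, for $r=1,2,4,\dots$. By integration by parts, the Fourier coefficients of a piece are $O(r^{a-2}(1+|x|/r)^{-4})$. By Poisson summation, its sum differs from its Fourier coefficient by $O(r^{a+2}L^{-4})$ when $r\le CL$. The pieces with $r>CL$ do not contribute to the sum, and their coefficients add up to $O(L^{a-2})$. So the sum equals the Fourier coefficient of $m$ up to $O(L^{a-2})$.

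Let $\chi$ be a cutoff near $0$. The same decomposition shows that $m-\chi m_0$ has Fourier coefficients $O(|x|^{a-3})$. Finally, the transform of $(1-\chi)m_0$ decays rapidly on $|x|\ge1$.
\end{proof}

By odd reflection, $Q^{-1}(x,z)$ is a signed sum of four images of the torus kernel with symbol $1/\widehat Q$. Apply Lemma~\ref{l.fourier} to first and second differences of that kernel. For $x,z\in\Lambda$ with $|z|\le L/4$ and $x\ne z$, we get
\begin{align}
\nabla_xQ^{-1}(x,z)&=-\frac{x-z}{2\pi K|x-z|^2}+O(|x-z|^{-2}+L^{-1}),\label{e.green1}\\
|\nabla_x\nabla_zQ^{-1}(x,z)|&\le C|x-z|^{-2}.\label{e.green2}
\end{align}
Here $\nabla$ is the discrete gradient, and both quantities are $O(1)$ at $x=z$.

\section{Averaging over the phases}\label{sect:exact}

\subsection{Main formula}

Let $\Omega$ be any domain as in Section~\ref{sect:neumann}. Let $\theta$ be uniform on $\R^g/\Z^g$, and sample $h\in\theta+\Z^g$ by \eqref{e.model}. For $u\in\R^g$ we set $u_\infty=0$.

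\begin{prop}\label{p.main}
For every $u\in\R^g$,
\begin{align}
\E\big[\langle u\cdot Qh\rangle^2\big]&=\sum_{\{j,k\}\subset\{1,\dots,g,\infty\}}W_{jk}\,(u_j-u_k)^2,\label{e.main}\\
\E\big[\langle(u\cdot Qh)^2\rangle-\langle u\cdot Qh\rangle^2\big]&=\pi^{-1}\,u\cdot Qu.\label{e.thermal}
\end{align}
\end{prop}

In the periodic case, \eqref{e.thermal} and \eqref{e.green1} give
\begin{equation}\label{e.thermal0}
\E\big[\langle h_0^2\rangle-\langle h_0\rangle^2\big]=\frac{\log L}{2\pi^2K}+O(1).
\end{equation}
This is the thermal variance of the random-phase model at $T/T_c=1/K$. It also shows that the squared logarithm in Theorem~\ref{thm:main} comes entirely from $\langle h\rangle$.

We will study the entire function
\[
\Phi(u)=\int_{\R^g/\Z^g}\frac{\Theta(\theta+u)}{\Theta(\theta)}\,d\theta,\qquad u\in\C^g.
\]
By \eqref{e.poisson},
\begin{equation}\label{e.laplace}
\E\big[e^{-\pi u\cdot Qh}\big]=e^{\frac\pi2u\cdot Qu}\,\Phi(u).
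\end{equation}
Put $f=Qh$. Differentiating \eqref{e.poisson} gives $\nabla\log\Theta=-\pi\langle f\rangle$ and
\[
\partial_j\partial_k\log\Theta=-\pi Q_{jk}+\pi^2\big(\langle f_jf_k\rangle-\langle f_j\rangle\langle f_k\rangle\big).
\]
Derivatives of $\log\Theta$ integrate to zero over the torus. This proves \eqref{e.thermal}, and it also gives
\begin{equation}\label{e.hess}
\Phi(0)=1,\qquad\nabla\Phi(0)=0,\qquad\partial_j\partial_k\Phi(0)=\pi^2\,\E\big[\langle f_j\rangle\langle f_k\rangle\big].
\end{equation}

\subsection{Phases as boundary points}

The next lemma is classical for real curves; see \cite[Chapter VI]{Fay}. We include the short proof.

\begin{lemma}\label{l.divisor}
For $\theta\in\R^g$, the function $z\mapsto\Theta(\theta-J(z))$ has one zero $p_k$ on each of $\gamma_1,\dots,\gamma_g$, and no other zeros. The map $\theta\mapsto(p_1,\dots,p_g)$ is a diffeomorphism from $\R^g/\Z^g$ onto $\gamma_1\times\dots\times\gamma_g$. For a suitable representative of $\kappa$,
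\[
\theta=\sum_kJ(p_k)-\kappa,\qquad d\theta=\det\big(v_l(p_k)\big)_{l,k}.
\]
\end{lemma}
\begin{proof}
The function is positive at $z=o$. By \eqref{e.abel}, on $\gamma_k$ it equals $\Theta(t+\frac12\tau e_k)$ with $t=\theta-\re J(z)$. Up to a nonzero constant, $e^{i\pi t_k}\Theta(t+\frac12\tau e_k)$ is
\[
\sum_{q\in\Z^g+e_k/2}\exp(i\pi\,q\cdot\tau q+2\pi i\,q\cdot t).
\]
This sum is real, and it changes sign when $z$ goes once around $\gamma_k$. So there is a zero on each $\gamma_k$. By (T1) there are no others, and the formula for $\theta$ holds. Note that the imaginary part of $\sum_kJ(p_k)$ is constant.

Suppose that $\det(v_l(p_k))=0$ for some points $p_k\in\gamma_k$. Then a nonzero real combination of the $v_l$ vanishes at every $p_k$. It is real along each $\gamma_k$, so it has an even number of zeros there. This gives at least $2g$ zeros, whereas a holomorphic $1$-form has $2g-2$. Hence $p\mapsto\sum_kJ(p_k)-\kappa$ is a covering map of tori. Since $\oint_{\gamma_k}v_l=\delta_{kl}$, it has degree one. So it is an orientation-preserving diffeomorphism, and $\theta\mapsto p$ is its inverse.
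\end{proof}

\subsection{An averaged differential}

For $w\in\Omega$ and $u\in\C^g$, define a $1$-form in $z$ by
\begin{align*}
T_{\theta,u}(z)&=\frac{S_{\theta+u}(w,z)\,S_\theta(z,o)}{\Theta(\theta)\,S_\theta(w,o)}\\
&=\frac{\Theta(\theta+u+J(z)-J(w))}{\Theta(\theta)}\cdot\frac{\Theta(\theta-J(z))}{\Theta(\theta-J(w))}\cdot\frac{E(w,o)}{E(w,z)E(z,o)} .
\end{align*}
By Lemma~\ref{l.divisor}, the theta functions in the denominator do not vanish for real $\theta$. So we can define
\[
\T^w_u(z)=\int_{\R^g/\Z^g}T_{\theta,u}(z)\,d\theta,
\]
which is entire in $u$. The key property is (iii) below, which holds only after averaging over $\theta$.

\begin{lemma}\label{l.RH}
The form $\T^w_u$ has the following properties.
\begin{enumerate}
\item[(i)] It is meromorphic on $\Sigma^\circ$ and analytic up to the cuts. Its only possible poles are simple, at $w$ and $o$, with residues $\Phi(u)$ and $-\Phi(u)$.
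\item[(ii)] On $\gamma_j$ we have $(\T^w_u)_-=e^{-2\pi iu_j}(\T^w_u)_+$, for $1\le j\le g$.
\item[(iii)] We have $\oint_{\gamma_j}(\T^w_u)_\pm=0$, for $1\le j\le g$.
\end{enumerate}
In particular $\T^w_0=\eta_w$.
\end{lemma}
\begin{proof}
By (T2), $T_{\theta,0}$ is single-valued on $\Sigma$. The quotient
\[
T_{\theta,u}/T_{\theta,0}=\Theta(\theta+u+J(z)-J(w))/\Theta(\theta+J(z)-J(w))
\]
is single-valued on $\Sigma^\circ$. It is multiplied by $e^{-2\pi iu_j}$ when $J(z)$ increases by $\tau e_j$. This proves (ii). The location of the poles and the residue at $w$ are read off from the definition. The residue at $o$ will follow from (iii) and the residue theorem.

To prove (iii), change variables from $\theta$ to $(p_1,\dots,p_g)$. Fix $p_k$ for $k\ne j$ and write $p=p_j$. Then $\theta=e+J(p)$, where $e$ does not depend on $p$. Let $p$ and $z$ vary in the same lift of $\gamma_j$ to the universal cover. We have $\Theta(e)=\Theta(\theta-J(p))=0$. By (T2) the kernel $S_e$ has rank at most one, so on the universal cover
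\[
\Theta(e+J(p)-J(z))=E(z,p)\,a(p)\,b(z)
\]
with $a$ and $b$ holomorphic.

For $p\in\gamma_j$, Lemma~\ref{l.divisor} tells us the zeros in $z$ of the left side. It follows that $a(p)$, $b(o)$ and $b(w)$ are nonzero, and that $b(p_k)=0$ for $k\ne j$. Letting $z\to p$ gives $ab=\sum_l\partial_l\Theta(e)v_l$. So $ab$ is a nonzero holomorphic $1$-form on $\Sigma$ that vanishes at the points $p_k$, $k\ne j$. Such forms make up a one-dimensional space, because the matrix $(v_l(p_k))$ is invertible. As a function of $p$, the Jacobian $\det(v_l(p_k))$ lies in this space. Hence it is a constant multiple of $a(p)b(p)$.

Substituting these expressions, we find that the factors $a(p)$ cancel. Up to a factor independent of $z$ and $p$, the product $T_{\theta,u}(z)\det(v_l(p_k))$ equals
\[
\Theta\big(e+u+J(p)+J(z)-J(w)\big)\,\frac{b(z)\,b(p)\,E(z,p)}{E(o,z)E(o,p)E(w,z)E(w,p)} .
\]
This is antisymmetric in $(z,p)$. So its integral over $\gamma_j\times\gamma_j$ is zero. Integrating over the other $p_k$ gives (iii).
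\end{proof}

The form $\T^w_u-\Phi(u)\eta_w$ has no pole at $z=w$. Let $R_u(w)$ be its value there, viewed as a $1$-form in $w\in\Omega$.

\begin{lemma}\label{l.derivative}
If $\gamma_k'\subset\Omega$ is a loop homotopic to $\gamma_k$, then $\partial_k\Phi(u)=\oint_{\gamma_k'}R_u$.
\end{lemma}
\begin{proof}
The last factor in $T_{\theta,u}$ does not depend on $\theta$ or $u$, and it has residue $1$ at $z=w$. Expand the other two factors to first order in $z-w$, and use $\eta_w=\T^w_0$ and $\nabla\Phi(0)=0$. This gives
\[
R_u(w)=\sum_l\partial_l\Phi(u)\,v_l(w)+\int\Big(\frac{\Theta(\theta+u)}{\Theta(\theta)}-\Phi(u)\Big)\,d_w\log\Theta(\theta-J(w))\,d\theta .
\]
By Lemma~\ref{l.divisor}, the winding number of $\Theta(\theta-J(w))$ along $\gamma_k'$ is continuous in $\theta$, hence constant. The bracket has mean zero, so the second term integrates to zero along $\gamma_k'$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.main}}

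It remains to prove \eqref{e.main}. Fix distinct $j,k\in\{1,\dots,g\}$, and let $\dot\T$ be the derivative of $\T^w_u$ in $u_j$ at $u=0$. By Lemma~\ref{l.RH} and \eqref{e.hess}, $\dot\T$ is holomorphic on $\Sigma\setminus\gamma_j$ and has zero periods along the cuts. On $\gamma_j$ it satisfies $\dot\T_+-\dot\T_-=2\pi i\,\eta_w$. These properties determine $\dot\T$, because a holomorphic form on $\Sigma$ with zero $a$-periods vanishes.

Fix $s_0\in\gamma_j$ and put $F(s,w)=\int_{s_0}^s\eta_w$, which is single-valued in $s\in\gamma_j$. By (T3) and the jump formula for Cauchy integrals, $\oint_{s\in\gamma_j}F(s,w)\K(s,z)$ has the properties just listed. So it equals $\dot\T(z)$. Lemma~\ref{l.derivative} now gives
\[
\partial_j\partial_k\Phi(0)=\oint_{w\in\gamma_k'}\oint_{s\in\gamma_j}F(s,w)\,\K(s,w).
\]
Since $d_sd_wF=\K$, the integrand is holomorphic in $w$ up to $\gamma_k$, and we may move $\gamma_k'$ onto $\gamma_k$. After an integration by parts the right side is $-I_{jk}(F,F)$. By Lemma~\ref{l.KN} and \eqref{e.I}, this equals $-\pi^2W_{jk}$. So \eqref{e.hess} yields
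\begin{equation}\label{e.offdiag}
\E\big[\langle f_j\rangle\langle f_k\rangle\big]=-W_{jk}.
\end{equation}

Put $h_\infty=\theta_\infty=0$ and $f_\infty=-\sum_{j\le g}f_j$. Then every $f_j$ is the flux through $\gamma_j$ of the harmonic function with boundary values $h$. Subtracting $h_m$ from all heights changes neither the fluxes nor the energy. The new phases $(\theta_j-\theta_m)_{j\ne m}$ are again independent and uniform modulo $1$. A M\"obius map makes $\gamma_m$ the outer curve. Choosing $m\notin\{j,k\}$, we see that \eqref{e.offdiag} holds for all distinct $j,k\in\{1,\dots,g,\infty\}$. The fluxes sum to zero, so this determines the diagonal terms as well, and \eqref{e.main} follows. \qed

\subsection{The ground state}

For an oriented edge $pq$ of $G^*$ and $u\in\C^\Lambda$, let $b_{pq}=b_{pq}(u)$ be the value of $u$ on the face to the left of $pq$ minus its value on the face to the right. As before $u_\infty=0$. Define the antisymmetric forms $\B_x(\alpha,\beta)=\oint_{\gamma_x}\alpha\,d\beta$. Let $\LL_u$ be the matrix, on functions vanishing at the root $o$, of the bilinear form
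\begin{equation}\label{e.L}
\sum_{\{p,q\}}\frac{b_{pq}}2\coth\frac{b_{pq}}2\,(\alpha_p-\alpha_q)(\beta_p-\beta_q)+\sum_{x\in\Lambda}u_x\,\B_x(\alpha,\beta).
\end{equation}
Sums and products over $\{p,q\}$ run over the edges of $G^*$.

\begin{prop}\label{p.ground}
The ground state satisfies, for $u\in\C^\Lambda$ with all $|\im b_{pq}|<2\pi$,
\begin{equation}\label{e.det}
\E\big[e^{u\cdot Qh}\big]=\frac{\det\LL_u}{\det\LL_0}\prod_{\{p,q\}}\frac{\sinh(b_{pq}/2)}{b_{pq}/2}.
\end{equation}
Moreover, for real $u$,
\begin{equation}\label{e.groundvar}
\E\big[(u\cdot Qh)^2\big]=\sum_{\{x,y\}\subset\Lambda\cup\{\infty\}}W_{xy}(u_x-u_y)^2+\sum_{\{p,q\}}\frac{1+2r_{pq}}{12}\,b_{pq}^2,
\end{equation}
where $r_{pq}\in[0,1]$ is the effective resistance between $p$ and $q$ in $G^*$.
\end{prop}
\begin{proof}
The ground state is uniform on the Voronoi cell
\[
V=\{h:\ (h+n)\cdot Q(h+n)\ge h\cdot Qh\text{ for all }n\in\Z^\Lambda\},
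\]
which has volume one. For an antisymmetric function $j$ on the oriented edges of $G^*$, define $\dv j\in\R^\Lambda$ by $u\cdot\dv j=\sum_{\{p,q\}}j_{pq}b_{pq}(u)$. Then $\dv j=0$ if and only if $j_{pq}=\psi_p-\psi_q$ for some $\psi$ with $\psi_o=0$. Let $\mathcal Z=\{\dv j:|j|\le\frac12\}$. If $Qh=\dv j$ with $|j|\le\frac12$, and $n\in\Z^\Lambda$, then
\[
(h+n)\cdot Q(h+n)-h\cdot Qh=\sum_{\{p,q\}}\big(b_{pq}(n)^2+2j_{pq}b_{pq}(n)\big)\ge0.
\]
So $\mathcal Z\subset QV$.

For a spanning tree $\mathsf t$ of $G^*$, oriented towards $o$, let $P_{\mathsf t}$ be the cube of all $j$ with $|j|\le\frac12$ and $j_{pq}=\frac12$ for $pq\in\mathsf t$. We claim that the sets $\dv P_{\mathsf t}$ tile $\mathcal Z$.

Given $j$ with $|j|\le\frac12$, let $\psi_p$ be the length of a shortest directed path from $p$ to $o$, where an oriented edge has length $\frac12-j$. Then $j_{pq}+\psi_p-\psi_q\le\frac12$ for every oriented edge, with equality on a tree of shortest paths. So the sets $\dv P_{\mathsf t}$ cover $\mathcal Z$.

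Suppose next that $j\in P_{\mathsf t}$ and $j'\in P_{\mathsf t'}$ satisfy $j'_{pq}-j_{pq}=\psi_p-\psi_q$ with $\psi_o=0$. Following $\mathsf t$ to the root gives $\psi\le0$, and following $\mathsf t'$ gives $\psi\ge0$. So $j=j'$, and if $\mathsf t\ne\mathsf t'$ this point lies on the boundary of both cubes. This proves the claim.

The edges outside $\mathsf t$ are dual to a spanning tree of $\Lambda\cup\{\infty\}$. Removing its leaves one at a time shows that $\dv$ has Jacobian $\pm1$ on $P_{\mathsf t}$. So the volume of $\mathcal Z$ is the number of spanning trees. By the matrix-tree theorem this is $\det Q$, the volume of $QV$. Hence $Qh$ has the law of $\dv j$, where $\mathsf t$ is a uniform spanning tree and $j$ is uniform in $P_{\mathsf t}$. Thus
\[
\E\big[e^{u\cdot Qh}\big]=\frac1{\det\LL_0}\sum_{\mathsf t}\prod_{pq\in\mathsf t}e^{b_{pq}/2}\prod_{\{p,q\}\notin\mathsf t}\frac{\sinh(b_{pq}/2)}{b_{pq}/2}.
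\]
After factoring out the product in \eqref{e.det}, each oriented tree edge has weight $\frac b2\coth\frac b2+\frac b2$, with $b=b_{pq}$. The Laplacian with these directed weights has the bilinear form \eqref{e.L}, because
\[
\sum_{\{p,q\}}b_{pq}\,\frac{\alpha_p+\alpha_q}2\,(\beta_p-\beta_q)=\sum_xu_x\B_x(\alpha,\beta).
\]
So \eqref{e.det} follows from the directed matrix-tree theorem.

Now expand the logarithm of \eqref{e.det} at $u=0$, using $\LL_0^{-1}=N$. The linear term vanishes since $\tr(N\B_x)=0$. The quadratic term is
\[
\sum_{\{p,q\}}\Big(\frac1{24}+\frac{r_{pq}}{12}\Big)b_{pq}^2-\frac12\sum_{x,y}u_xu_y\tr(N\B_xN\B_y).
\]
Writing $N=\sum_i\phi_i\otimes\phi_i$, we get $\tr(N\B_xN\B_y)=\sum_{i,l}\B_x(\phi_i,\phi_l)\B_y(\phi_l,\phi_i)=W_{xy}$. Each edge is traversed once in each direction by the cycles $\gamma_y$, so $\sum_{y\in\Lambda\cup\{\infty\}}W_{xy}=0$. This gives \eqref{e.groundvar}.
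\end{proof}

\section{One- and two-point estimates}\label{sect:estimates}

From now on we treat the two models together. We first estimate the weights $W_{xy}$ and then sum them. Write $d(x)=\dist(x,\partial D)$, and let $H(x)$ be the Hessian matrix of $\frac K{2\pi}\log|x|$.

\subsection{The weights}

\begin{lemma}\label{l.mixed}
Let $x\in\Lambda$ and $y\in\Lambda\cup\{\infty\}$ be distinct, and let $s\in\gamma_x$ and $t\in\gamma_y$. Then $|\partial_s\partial_tN(s,t)|\le C(1+|s-t|)^{-2}$. If $y\in\Lambda$, then
\[
\partial_s\partial_tN(s,t)=\partial_sX(s)\cdot H(x-y)\,\partial_tX(t)+O\big(|x-y|^{-3}+d(x)^{-2}\big).
\]
\end{lemma}
\begin{proof}
We start with the perforated torus of side $2L$. Let $\Pi$ be the orthogonal projection onto gradients there, and let $\Pi_{xy}$ be its block between the unit cells centered at $x$ and $y$. Let $P(k)$ be the orthogonal projection of $L^2(Y;\C^2)$ onto $(\nabla+ik)H^1(Y)$. Decomposing under lattice translations gives
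\[
\Pi_{xy}=\frac1{(2L)^2}\sum_{k\in\frac\pi L\Z^2/2\pi\Z^2}e^{ik\cdot(x-y)}\,m(k),\qquad m(k)=e^{ik\cdot s}P(k)e^{-ik\cdot s},
\]
where $e^{\pm ik\cdot s}$ act by multiplication on the cell centered at $0$. The function $m$ is $2\pi\Z^2$-periodic. For $k\notin2\pi\Z^2$ the operator $\nabla+ik$ is injective on $H^1(Y)$, and hence bounded below by Rellich's theorem. So $m$ is smooth there.

By the Poincar\'e inequality, the projection $P_0(k)$ onto the image of the mean-zero functions is smooth near $k=0$. The constant function contributes the additional direction $\nu_k=(1-P_0(k))k$. This is smooth in $k$ and equals $\nabla(k\cdot X)+O(|k|^2)$. So for small $k\ne0$,
\[
P(k)=P_0(k)+\|\nu_k\|^{-2}\,\nu_k\otimes\overline{\nu_k}.
\]
By Lemma~\ref{l.area}, $m$ satisfies the hypothesis of Lemma~\ref{l.fourier} with $a=0$ and
\[
m_0(k)=P_0(0)+K\sum_{i,l}\frac{k_ik_l}{|k|^2}\,\nabla X_i\otimes\nabla X_l .
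\]
The term $k=0$ is $O(L^{-2})$. Hence, in operator norm and for $0<|x-y|_\infty\le L$,
\begin{equation}\label{e.block}
\Pi_{xy}=\sum_{i,l}H_{il}(x-y)\,\nabla X_i\otimes\nabla X_l+O(|x-y|^{-3}+L^{-2}).
\end{equation}
Also $\|\Pi_{xx}\|\le1$.

We next turn these bounds into pointwise ones. Choose disjoint neighborhoods, of fixed size, of $s$ and $t$. On these, the kernel of $\Pi$ and the main term in \eqref{e.block} are, in each variable, gradients of harmonic functions with zero normal derivative on the holes. By elliptic regularity, evaluating such a gradient at the center is a uniformly bounded functional of its restriction to the neighborhood in $L^2$. Applying this in both variables gives the two estimates on the torus, with $L$ in place of $d(x)$.

Finally, the mixed derivative of $N$ is the sum of the torus kernels over the four images of $t$ under the reflections in the sides of $D$. Each of the three nontrivial images is at torus distance at least $\max(|s-t|,\dist(s,\partial D))$ from $s$. This proves the lemma at positive temperature.

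For the ground state, $m(k)$ is the orthogonal projection of $\C^2$ onto the vector $(e^{ik_1}-1,e^{ik_2}-1)$. Lemma~\ref{l.fourier} and the same reflections apply directly.
\end{proof}

\begin{prop}\label{p.weights}
For distinct $x,y\in\Lambda$ we have $|W_{xy}|\le C|x-y|^{-4}$ and
\begin{equation}\label{e.W}
W_{xy}=\frac{K^2\A^2}{2\pi^2|x-y|^4}+O\big(|x-y|^{-5}+|x-y|^{-2}d(x)^{-2}\big).
\end{equation}
Moreover, for all $u\in\R^\Lambda$,
\begin{equation}\label{e.var}
\E\big[(u\cdot Qh)^2\big]=\frac12\sum_{x\ne y\in\Lambda}W_{xy}(u_x-u_y)^2+O(\DD(u))\le C\,\DD(u)\log L .
\end{equation}
\end{prop}
\begin{proof}
The first bound follows from \eqref{e.I} and Lemma~\ref{l.mixed}. Put $H=H(x-y)$ and $F(s,t)=X(s)\cdot HX(t)$. By \eqref{e.I} and Lemma~\ref{l.mixed}, the difference $I_{xy}(N,N)-I_{xy}(F,F)$ is bounded by the error term in \eqref{e.W}. By Lemma~\ref{l.area},
\[
I_{xy}(F,F)=\sum_{a,b,a',b'}H_{ab}H_{a'b'}\oint_{\gamma_x}X_{a'}\,dX_a\oint_{\gamma_y}X_b\,dX_{b'}=-2\A^2\det H.
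\]
Since $\det H=-K^2/(4\pi^2|x-y|^4)$, we obtain \eqref{e.W}.

For the outer curve, \eqref{e.I} and Lemma~\ref{l.mixed} give $|W_{x\infty}|\le Cd(x)^{-2}$. Hardy's inequality along rows and columns gives $\sum_xu_x^2\,d(x)^{-2}\le C\DD(u)$. So the equality in \eqref{e.var} follows from Propositions~\ref{p.main} and~\ref{p.ground}. The inequality follows from $\sum_x(u_{x+\xi}-u_x)^2\le C|\xi|^2\DD(u)$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:ground}}

For \eqref{e.one}, let $P=\{0\}$, $R=L/8$ and $u=Q^{-1}\delta_0$. For \eqref{e.two}, let $P=\{0,z\}$, $R=|z|$ and $u=Q^{-1}(\delta_0-\delta_z)$. In both cases we need the second moment of $u\cdot Qh$. Write $\ell=\ell(x)=\dist(x,P)$. By \eqref{e.green1} and \eqref{e.green2},
\begin{equation}\label{e.grad}
|\nabla u(x)|\le\frac{CR}{(1+\ell)(R+\ell)}.
\end{equation}
In particular $\DD(u)=O(\log R)$. We split the sum in \eqref{e.var} into three parts.

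\emph{Pairs with $|x-y|>\ell(x)/2$.} Consider those with $r\le|x-y|<2r$. Both points lie in a square $S$ of side $12r$ centered at a point of $P$. By the Sobolev--Poincar\'e inequality from $L^1$ to $L^2$ and \eqref{e.grad},
\[
r^{-4}\sum_{x,y\in S}(u_x-u_y)^2\le Cr^{-2}\Big(\sum_S|\nabla u|\Big)^2\le C\min\Big(1,\frac Rr\log\Big(2+\frac rR\Big)\Big)^2 .
\]
Summing over dyadic $r$ gives $O(\log R)$.

\emph{Pairs with $|x-y|\le\ell(x)/2$ and $\ell(x)>R/4$.} Here $|u_x-u_y|\le CR|x-y|/\ell^2$. The contribution is at most $C\sum_{x:\,\ell>R/4}R^2\ell^{-4}\log(2+\ell)=O(\log R)$.

\emph{Pairs with $|x-y|\le\ell(x)/2$ and $\ell(x)\le R/4$.} Then $\ell\ge2$ and $d(x)\ge L/4$. Let $p$ be the point of $P$ closest to $x$, and put $n=(x-p)/\ell$ and $\xi=y-x$. By \eqref{e.green1},
\[
u_y-u_x=\pm\frac{n\cdot\xi}{2\pi K\ell}+O\Big(\frac{|\xi|^2}{\ell^2}+\frac{|\xi|}R\Big).
\]
We also have $\sum_{0<|\xi|\le\ell/2}(n\cdot\xi)^2|\xi|^{-4}=\pi\log\ell+O(1)$. So by \eqref{e.W},
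\[
\frac12\sum_{0<|y-x|\le\ell/2}W_{xy}(u_x-u_y)^2=\frac{\A^2}{16\pi^3}\frac{\log\ell}{\ell^2}+O\Big(\frac1{\ell^2}+\frac{\log\ell}{\ell R}\Big).
\]
Around each point of $P$, the sum of $\ell^{-2}\log\ell$ over $x$ is $\pi\log^2R+O(\log R)$. The errors sum to $O(\log R)$.

Altogether,
\[
\E\big[(u\cdot Qh)^2\big]=|P|\,\frac{\A^2}{16\pi^2}\log^2R+O(\log R),
\]
which proves both theorems. \qed

\section{Gaussian limits}\label{sect:gauss}

\subsection{A zero-free strip}

For $u\in\R^\Lambda$, extended by zero, put $[u]=\max_{x\sim y}(1+|x|)|u_x-u_y|$.

\begin{prop}\label{p.strip}
There is $c>0$ such that, for all $L$ and all $u$ with $[u]\le1$, the entire function $\zeta\mapsto\E[e^{\zeta u\cdot Qh}]$ has no zeros with $|\im\zeta|\le c$.
\end{prop}

We use a variant of Wente's inequality \cite{Wen}. For a complex function $F$ in the plane, $\Jac F$ denotes its Jacobian determinant.

\begin{lemma}\label{l.wente}
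Let $S$ be a square of side at least $1$ centered at the origin. Let $\psi$ and $\rho>0$ be Lipschitz on $S$, with $\psi=0$ on $\partial S$ and $|\nabla\psi(s)|,|\nabla\rho(s)|\le\rho(s)/(1+|s|)$. Then, for all $F\in H^1(S;\C)$,
\[
\Big|\int_S\psi\Jac F\Big|\le C\int_S\rho\,|\nabla F|^2 .
\]
\end{lemma}
\begin{proof}
Take a dyadic partition of unity $\chi_0,\dots,\chi_m$ on $S$, with $\chi_m=1$ on $\partial S$ and $|\nabla\chi_i|\le C2^{-i}$. Here $\chi_i$ is supported in a square annulus $A_i$ of size $2^i$, the set $A_0$ is a square, and only consecutive $A_i$ overlap. On each $A_i$, the weight $\rho$ is constant up to a bounded factor. Let $c_i$ be a value of $\psi$ on $A_i$, with $c_m=0$. Then
\[
\psi=\sum_{i\le m}\chi_i\,(\psi-c_i)+\sum_{i<m}(c_i-c_{i+1})(\chi_0+\dots+\chi_i).
\]
So $\psi=\sum_i\psi_i$, where $\psi_i$ vanishes on $\partial S$ and $|\nabla\psi_i|\le C2^{-i}\rho\,\mathbf 1_{A_i}$. Let $F_i$ be the mean of $F$ on $A_i$. Stokes' theorem and the Poincar\'e inequality give
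\[
\Big|\int\psi_i\Jac F\Big|\le C\int_{A_i}|\nabla\psi_i|\,|F-F_i|\,|\nabla F|\le C\int_{A_i}\rho\,|\nabla F|^2 .
\]
Now sum over $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.strip}]
We begin with positive temperature. By \eqref{e.laplace}, it is enough to consider the zeros of $\Phi(\zeta u)$. Choose a Lipschitz function $\tilde u$ on $D$ that equals $u_x$ on $x+B$, vanishes on $\partial D$, and satisfies $|\nabla\tilde u(s)|\le C/(1+|s|)$.

\emph{Step 1: uniqueness.} We claim that if $|\im\zeta|$ is small, then any form $\T$ that is holomorphic on $\Sigma^\circ$ up to the cuts, and satisfies (ii) and (iii) of Lemma~\ref{l.RH} with $\zeta u$ in place of $u$, is zero.

By (iii), $\T$ has a primitive on $\Sigma^\circ$. Its restrictions to the two sheets give a holomorphic function $F$ and an antiholomorphic function $G$ on $\Omega$. They satisfy $F=G$ on $\partial D$, and $G=e^{-2\pi i\zeta u_x}F+\text{const}$ on $\gamma_x$. Extend both harmonically into the holes, and put $\rho=\exp(2\pi\tilde u\im\zeta)$. Then:
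\begin{itemize}
\item in the holes, $\rho\Jac F=\rho^{-1}\Jac G$;
\item in $\Omega$, $\Jac F=\frac12|\nabla F|^2$ and $\Jac G=-\frac12|\nabla G|^2$;
\item $\int_D\Jac F=\int_D\Jac G$, because $F=G$ on $\partial D$.
\end{itemize}
Therefore
\begin{align*}
\frac12\int_\Omega\big(\rho|\nabla F|^2+\rho^{-1}|\nabla G|^2\big)&=\int_D(\rho-1)\Jac F-\int_D(\rho^{-1}-1)\Jac G\\
&\le C|\im\zeta|\int_D\big(\rho|\nabla F|^2+\rho^{-1}|\nabla G|^2\big),
\end{align*}
by Lemma~\ref{l.wente} with the weights $\rho^{\pm1}$. The energy of the harmonic extension to a hole is at most $C$ times the energy in the rest of its cell. So the last integral may be taken over $\Omega$, at the cost of a larger $C$. For small $|\im\zeta|$ this forces $\nabla F=\nabla G=0$, which proves the claim.

\emph{Step 2: no zeros.} Suppose that $\Phi(\zeta u)$ has a zero of order $m\ge1$ at a point $\zeta_0$ of this strip. Fix $w\in\Omega$ and expand $\T^w_{\zeta u}$ in powers of $\zeta-\zeta_0$. By Lemma~\ref{l.RH}(i), the coefficients of order less than $m$ have no poles. The first nonzero coefficient satisfies (ii) and (iii) at $\zeta_0$. By Step 1 its order is therefore at least $m$. Hence $R_{\zeta u}(w)$ vanishes to order at least $m$ at $\zeta_0$, for every $w$. By Lemma~\ref{l.derivative}, so does $\frac d{d\zeta}\Phi(\zeta u)$. This is a contradiction.

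\emph{The ground state.} We use \eqref{e.det}. For small $|\im\zeta|$, the product in \eqref{e.det} is nonzero, and $\re(\frac b2\coth\frac b2)\ge\frac12$ for every $b=b_{pq}(\zeta u)$. Let $\alpha$ be a complex function on $G^*$ vanishing at $o$, and interpolate it bilinearly in each bounded face. Then $\B_x(\bar\alpha,\alpha)$ is $-2i$ times the integral of $\Jac\alpha$ over the face $x$. In particular it is purely imaginary.

Choose $\tilde u$ on the square enclosed by $\gamma_\infty$, vanishing on $\gamma_\infty$, with $|\nabla\tilde u(s)|\le C/(1+|s|)$ and $|\tilde u-u_x|\le C$ on the face $x$. Lemma~\ref{l.wente} with $\rho=1$ gives $|\sum_xu_x\B_x(\bar\alpha,\alpha)|\le C\sum_{\{p,q\}}|\alpha_p-\alpha_q|^2$. Hence
\[
\re\big(\bar\alpha\cdot\LL_{\zeta u}\alpha\big)\ge\big(\tfrac12-C|\im\zeta|\big)\sum_{\{p,q\}}|\alpha_p-\alpha_q|^2 ,
\]
so $\LL_{\zeta u}$ is invertible for small $|\im\zeta|$.
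\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauss}}

The passage from a zero-free region to a central limit theorem is due to Michelen and Sahasrabudhe \cite{MS} and to Eremenko and Fryntov \cite{EF}. We give their argument in the form that we need.

\begin{lemma}\label{l.cumulant}
Let $Z$ be a centered random variable, and let $M(\zeta)=\E[e^{\zeta Z}]$. Suppose that $\log M(t)=O(1+t^2)$ on $\R$, and that $M$ has no zeros with $|\im\zeta|\le4r$. Then the cumulants of $Z$ satisfy $|\kappa_{n+1}|\le n\,n!\,r^{1-n}\kappa_2$ for $n\ge1$.
\end{lemma}
\begin{proof}
The function $V=\log|M|$ is harmonic in the strip. For real $t,y$ it satisfies $V(t)\ge0$ and $V(t+iy)\le V(t)$. Harnack's inequality in discs centered on $\R$ then gives $|V(t+iy)|=O(1+t^2)$ for $|y|\le2r$.

For $0<b\le r$, the harmonic function $V(t+iy)-V(t+i(2b-y))$ is nonnegative on $y=0$ and zero on $y=b$. By the Phragm\'en--Lindel\"of principle it is nonnegative in between. So $\im(\log M)'=-\partial_yV\ge0$ on $y=b$. In particular,
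\[
\sum_{n\ge1}\frac{\kappa_{n+1}}{n!}\,r^n\sin n\vartheta\ge0\qquad\text{for }0\le\vartheta\le\pi .
\]
Integrate against $\sin n\vartheta$ and use $|\sin n\vartheta|\le n\sin\vartheta$.
\end{proof}

The law of $h$ is symmetric, so $Z=u\cdot Qh$ is centered. The growth condition in Lemma~\ref{l.cumulant} holds by \eqref{e.laplace}, since $\Phi$ is bounded on $\R^g$. For the ground state it holds because $Z$ is bounded. Suppose that $[u]$ stays bounded as $L\to\infty$ and that $\E[Z^2]\to\infty$. By Proposition~\ref{p.strip} and Lemma~\ref{l.cumulant}, each cumulant of $Z$ is $O(\E[Z^2])$. So $Z/\E[Z^2]^{1/2}$ converges to a standard Gaussian variable.

For part 1, take $u=Q^{-1}\delta_0$. Then $[u]\le C$ by \eqref{e.grad}, and the variance is given by \eqref{e.one}.

For part 2, take $u=Q^{-1}(L^{-2}\varphi(\cdot/L))$. Suppose first that $\varphi$ is a nonzero finite combination of Dirichlet eigenfunctions of the unit square. Their rescaled restrictions to $\Lambda$ are eigenvectors of $Q$. So by \eqref{e.Qhat}, $u=U_L(\cdot/L)$, where $U_L$ vanishes on the boundary and converges in $C^2$ to $U=(-K\Delta)^{-1}\varphi$. In particular $[u]$ and $\DD(u)$ are bounded.

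Fix $\eps>0$. If $d(x)\ge\eps L$, then \eqref{e.W} and Taylor's formula give
\[
\frac12\sum_{y\ne x}W_{xy}(u_x-u_y)^2=\frac{K^2\A^2}{4\pi L^2}\,|\nabla U_L(x/L)|^2\log L+O_\eps(L^{-2}).
\]
The other $x$ contribute $O(\eps\log L)$ in total. So by \eqref{e.var},
\[
\frac{\E[Z^2]}{\log L}\longrightarrow\frac{K^2\A^2}{4\pi}\int|\nabla U|^2=\frac{\A^2}{8\pi^2}\,\big(\varphi,2\pi(-\Delta)^{-1}\varphi\big)=\frac{\A^2}{8\pi^2}\,\E\big[(\Gamma,\varphi)^2\big].
\]
This proves part 2 for such $\varphi$.

For any continuous $\varphi$, \eqref{e.var} and the bound $\|Q^{-1}\|\le CL^2$ give
\[
\limsup_{L\to\infty}\E[Z^2]/\log L\le C\|\varphi\|_{L^2}^2 .
\]
The general case follows by approximating $\varphi$ in $L^2$ by finite combinations of eigenfunctions. \qed

\end{document}
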